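# Classification of Ancient Stacked Pancake Solutions to Mean Curvature Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the closed ancient solutions to mean curvature flow in $\mathbb R^{n+1}$, $n\ge2$, that have finite entropy and are obtained by rotating a graph about an axis. Apart from shrinking spheres and ancient ovals, each is a stack of finitely many pancakes in a slab. A stack is determined by its asymptotic hyperplanes and by the radii of its tips and necks at a single time. The radii can be prescribed freely. We determine exactly which hyperplanes occur, and the answer is different for $n=2$, $n=3$ and $n\ge4$.

## 1. Introduction

A solution to mean curvature flow (MCF) is ancient if its time interval is unbounded below. Blow-up limits are ancient, so classifying these solutions underlies much of singularity analysis. The classification is now complete when the tangent flow at $-\infty$ is a cylinder of multiplicity one [ADS, CHH, CHHW, BL]. Much less is known when it is a hyperplane of higher multiplicity.

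The basic example of that kind is the ancient pancake [Wa, BLT]. Bourni, Langford and Tinaglia [BLT] proved that it is unique among closed, convex, rotationally symmetric ancient flows in a slab. Mramor and Yudowitz [MY] showed that convexity cannot be dropped: for $n\ge3$ they constructed an ancient flow resembling two pancakes joined by a neck. They left open its backwards asymptotics and its uniqueness, as well as longer stacks and the case $n=2$.

In this article we classify all finite entropy ancient flows in the class in which they work. Write points of $\mathbb R^{n+1}$ as $(x,y)\in\mathbb R\times\mathbb R^n$ and put $r=|y|$. A **rotational flow** is a smooth MCF of closed embedded hypersurfaces
$$M_t=\{r=u(x,t),\ a(t)\le x\le b(t)\},$$
where $u$ is smooth and positive for $a<x<b$ and vanishes at $a$ and $b$.

A **stack of $k$ pancakes** is an ancient rotational flow that lies in a slab $\{|x|\le W\}$ and for which $u(\cdot,t)$ has exactly $2k-1$ critical points for all $t\ll0$. It is **intact** at a given time if it is still smooth, with $2k-1$ critical points, at that time.

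Denote the critical points by $x_1<\dots<x_{2k-1}$, and set $x_0=a$, $x_{2k}=b$ and $\rho_i=u(x_i,t)$. The local maxima ($i$ odd) are the **tips** and the local minima ($i$ even) are the **necks**. Their radii form a point of
$$\mathcal A_k=\{\rho\in(0,\infty)^{2k-1}:\ \rho_1>\rho_2<\rho_3>\dots<\rho_{2k-1}\}.$$
The $j$-th **sheet** $x=v_j(r,t)$, $1\le j\le 2k$, is the inverse of $u$ on $[x_{j-1},x_j]$.

Given numbers $h_1\le\dots\le h_{2k}$, put $d_i=h_{i+1}-h_i$ and $d_0=d_{2k}=0$. We call $d_i$ a **thickness** if $i$ is odd and a **gap** if $i$ is even. We call $h$ **admissible** if it satisfies the following condition.

| Dimension | Condition |
|---|---|
| $n=2$ | every thickness is positive and every gap is zero |
| $n=3$ | $d_{i-1}+d_i+d_{i+1}>0$ for every odd $i$ |
| $n\ge4$ | every thickness is positive |

Our main result is the following.

**Theorem 1.1.** *Let $n\ge2$.*

1. *An ancient rotational flow of finite entropy is a shrinking sphere, an ancient oval, or a stack of $k$ pancakes for some $k\ge1$. A stack of $k$ pancakes has entropy $2k$.*
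2. *For every stack the **heights** $h_j=\lim_{t\to-\infty}v_j(\sqrt{|t|},t)$ exist and are admissible.*
3. *For every $k\geq 1$, every admissible $h$ and every $V\in\mathcal A_k$, there is exactly one stack of $k$ pancakes that has heights $h$ and is intact at time $0$ with radii $V$.*

Every stack is intact at time $0$ after a time translation, so the list is complete. The stacks of $k$ pancakes depend on $4k-1$ parameters when $n\ge3$ and on $3k$ parameters when $n=2$. The heights describe the distant past as follows.

**Theorem 1.2.** *For a stack with heights $h$, the following hold as $t\to-\infty$.*

1. *The first and last sheets converge locally smoothly to $\{x=h_1\}$ and $\{x=h_{2k}\}$.*
2. *If the gap $d_i$ is positive, sheets $i$ and $i+1$ together converge locally smoothly to the catenoid asymptotic to $\{x=h_i\}$ and $\{x=h_{i+1}\}$. If it is zero, they both converge to $\{x=h_i\}$, and $\rho_i(t)\le Ce^{-c|t|}$.*
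3. *If the thickness $d_i$ is positive, then $\rho_i(t)/|t|\to\pi/d_i$, and the profile near the tip converges to the Grim Reaper of width $d_i$. If it is zero, then $\rho_i(t)\ge e^{c|t|}$.*

The solution of [MY] is one of the stacks with $k=2$, so these theorems describe its asymptotics and the data that determine it. For $n=2$, the authors of [MY] suspected that catenoidal necks are obstructed, and that a neck might instead emerge from a cusp at $t=-\infty$. Both expectations are correct.

The case $n=3$ contains solutions of an unexpected kind. For instance, $h_1=h_2<h_3=h_4$ is admissible. It gives a closed ancient flow in $\mathbb R^4$, of entropy $4$ and contained in a slab, whose diameter grows at least exponentially in $|t|$.

**Corollary 1.3.**

1. *An ancient rotational flow of entropy less than $4$ is a shrinking sphere, an ancient oval or an ancient pancake. The constant $4$ is sharp.*
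2. *In $\mathbb R^3$, an ancient rotational flow of finite entropy whose curvature stays bounded as $t\to-\infty$ is convex.*

The closest earlier result is for curves. Choi, Seo, Su and Zhao [CSSZ2] proved that the non-convex embedded ancient curve shortening flows of finite entropy are the graphical trombones of Angenent and You [AY]. All of those are noncompact, and they have no analogue of the necks. Necks are the main difficulty here. They are unstable (see [MP]), and when a gap vanishes they collapse.

Our uniqueness proof does not need to resolve the necks. We compare one stack with translates of another, counting intersections only between corresponding sheets. The count is monotone and can be evaluated at $t=-\infty$. If the radii agree at one time, the count leaves no room for any difference between the flows. The resulting parametrization resembles Davis's theorem [Da] that a real polynomial with only real critical points is determined, up to an affine change of variable, by its critical values.

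For existence we follow the strategy of [MY] and take a limit of old-but-not-ancient flows, with a degree argument in place of their intermediate value argument. Counting intersections with catenoids is an idea from [AAG] that is also used in [MY].

We do not treat infinite entropy, so the half-infinite stacks conjectured in [MY] lie outside our class. The assumption that the profile is a graph cannot be omitted, as the tori of [An2, BLM] show.

## 2. Preliminaries

### 2.1 Rotationally symmetric flows

The profile function and the sheets satisfy
$$u_t=(\arctan u_x)_x-\frac{n-1}{u},\qquad v_t=(\arctan v_r)_r+\frac{n-1}{r}v_r. \tag{2.1}$$
We use the avoidance principle freely, together with three standard facts.

**(S) Sturmian principle** [An1], [AAG, §4]. Consider a solution of a linear parabolic equation on an interval that does not vanish at the endpoints. Its number of sign changes does not increase, and the same holds for radial solutions on a ball. After the initial time its zeros are finite and nonincreasing in number. A zero of order $p$ is the endpoint of $p$ curves of simple zeros coming from earlier times.

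This applies to $u_x$ and to differences of solutions of (2.1). Moreover, two rotational flows either coincide, or their profile curves meet in finitely many points at each time after the initial one [AAG, Theorem 4.1].

**(I) Interior estimates** [ES, EH]. If a MCF is the graph of $f$ over $B_R\times[t-R^2,t]$ and $\operatorname{osc}f\le\Lambda R$, then $|D^jf(0,t)|\le C(n,j,\Lambda)R^{-j}\operatorname{osc}f$ for $j\geq1$.

**(G) Gradient estimate** [AAG, Theorem 4.3]. The profile remains a graph as long as the flow is smooth. If $u\le\Lambda$ at time $s$, then $|u_x|\le C(n,\Lambda,\delta)$ on $\{u\ge\delta,\ t\ge s+\delta\}$. By [EH], all derivatives of $u$ obey similar bounds.

A rotational flow has **type $k$** on a time interval if $u_x$ changes sign exactly $2k-1$ times at each time. By (S), after the initial time such a flow has exactly $2k-1$ critical points, all nondegenerate. We use the notation $x_i,\rho_i,v_j$ for it, with $\rho_0=\rho_{2k}=0$. A stack that is intact at time $0$ has type $k$ on $(-\infty,0]$.

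Evaluating (2.1) at a critical point gives
$$\rho_i^2+2(n-1)t\quad\text{is decreasing at tips and increasing at necks.}\tag{2.2}$$

Let $\ell$ be a level separating $\rho_i$ from $\rho_{i\pm1}$. Let $A_i(\ell,t)$ be the area bounded by the line $r=\ell$ and sheets $i$ and $i+1$. Integrating (2.1) gives
$$\partial_tA_i=-\theta_i-\theta_{i+1}+(-1)^i(n-1)\int_{v_i(\ell,t)}^{v_{i+1}(\ell,t)}\frac{dx}{u},\tag{2.3}$$
where $\theta_j=\arctan|u_x|$ at the point of sheet $j$ at level $\ell$. For a tip we put $A_i=0$ when $\rho_i\le\ell$. If the flow lies in $\{|x|\le W\}$ and the adjacent necks stay below $\ell$, then
$$\partial_tA_i\ge-\pi-2(n-1)W/\ell\qquad(i\text{ odd}).\tag{2.4}$$

Finally, put
$$\mathcal L_\alpha=\partial_t-\alpha\partial_r^2-\frac{n-1}{r}\partial_r .$$
On $M_t$ we have $(\partial_t-\Delta)x=0$. For a function $\psi(r,t)$ we have $(\partial_t-\Delta)\psi=\mathcal L_\alpha\psi$ with $\alpha=|\nabla r|^2\in[0,1]$. A sheet satisfies $\mathcal L_\alpha v=0$ with $\alpha=(1+v_r^2)^{-1}$.

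Direct computation shows that the following functions satisfy $\mathcal L_\alpha\psi\ge0$ for every $\alpha\in[0,1]$ and all $\mu,\lambda>0$:
$$r^2+2nt,\qquad e^{n\mu^2t}\cosh\mu r,\qquad r^{2-n},\qquad e^{\lambda t-\sqrt\lambda\,r},\qquad (r^2+t-s)^{-1/4}.\tag{2.5}$$
The last requires $n\ge3$ and $t\ge s$.

### 2.2 Thin necks

**Lemma 2.1.** *There is $K=K(n)$ with the following property. Consider a flow of type $k$ on $[s,s']$ and a neck $i$ with $\rho_{i\pm1}>K\delta$ throughout. Suppose $u(\cdot,s)\le\delta$ on a subinterval of $[x_{i-1},x_{i+1}]$ of length $K\delta$. Then $s'-s<K\delta^2$, and $\rho_i\le K\delta$ on $[s,s']$.*

*Proof.* Place a scaled copy of Angenent's shrinking doughnut [An2] above this subinterval, centred at its midpoint $\xi$, with profile in $\{\delta<r<K\delta\}$. It stays outside $M_t$. Hence neither adjacent tip can cross $x=\xi$, and $\rho_i\le u(\xi,t)$ stays below the doughnut. The doughnut shrinks to $(\xi,0)$ within time $K\delta^2$. ∎

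The next lemma says that a neck cannot become very thin and then recover.

**Lemma 2.2.** *Let $u^l$ be flows of type $k$ on $[s_0,s_l]$, lying in a fixed slab, with $s_l\to s_*>s_0$. Suppose the tip radii stay in a fixed compact subset of $(0,\infty)$, and the neck radii at time $s_l$ are bounded away from zero. Then for each $s\in(s_0,s_*)$, uniformly in $l$, the neck radii are bounded away from zero on $[s,s_l]$, and the curvature and its derivatives are bounded there.*

*Proof.* The curvature bounds follow from the bound on the necks, by (G) away from the axis and by (I) on the first and last sheets.

Fix a neck $i$. By (G) the functions $\rho_i^l$ are locally equicontinuous after time $s_0$. A subsequence therefore converges to a continuous function $m$ on $(s_0,s_*]$ with $m(s_*)>0$. Suppose that $m(t_*)=0$.

Fix $r_1$ with $2r_1$ below all tip radii. Choose $\tau$ so that $[t_*-\tau,t_*+\tau]\subset(s_0,s_*)$ and $m<r_1/2$ on this interval. By (I), sheets $i$ and $i+1$ subconverge smoothly on $\{m(t)<r<2r_1\}$ to functions $v_-\le v_+$. By (G), $\pm\partial_rv_\pm>0$. By Lemma 2.1, $v_+-v_-\le Kr$ for small $r$. So whenever $m(t)=0$, the functions $v_\pm(\cdot,t)$ have a common limit $\xi(t)$ as $r\to0$.

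**Claim 1: $m$ does not vanish identically on any subinterval.**

Suppose $m=0$ on $[t_1,t_1+\tau']$. Shrink $\tau'$ so that $v_-(r_1,t)<\xi(t_1)<v_+(r_1,t)$ on this interval. For $c,\epsilon>0$, the function
$$\xi(t_1)+c\big(r^2+2(n-1)(t-t_1)-(n-1)\tau'\big)+\epsilon\log(r/r_1)$$
is a subsolution of $\mathcal L_\alpha$ for every $\alpha\in[0,1]$. If $c$ is small, independently of $\epsilon$, it lies below $v_+$ at $t=t_1$, at $r=r_1$ and near $r=0$. Hence it lies below $v_+$ throughout.

Letting $\epsilon\to0$ gives $\xi(t_1+\tau')>\xi(t_1)$. The same argument for $v_-$ gives the opposite inequality, a contradiction.

**Claim 2: $m=0$ on an interval to the right of $t_*$.**

Put $\xi=\xi(t_*)$. After shrinking $\tau$, there is $c>0$ with $v_-(r_1,t)<\xi-2c$ and $v_+(r_1,t)>\xi+2c$ for $|t-t_*|\le\tau$. By Claim 1 we can pick $s\in(t_*-\tau,t_*)$ with $m(s)>0$.

For $|z-\xi|\le c$, let $U_z$ be the profile of the catenoid with waist radius $\delta$ at $x=z$, restricted to $J_z=\{U_z\le r_1\}$. As $\delta\to0$, the length of $J_z$ tends to zero, and the slope of $U_z$ on $\{U_z\ge m(s)/2\}$ tends to infinity.

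Fix $\delta$ small and then $l$ large. The function $u^l-U_z$ is negative at the ends of $J_z$ for $|t-t_*|\le\tau$. By (G), at time $s$ it has at most one zero on each side of $z$. By (S), it has at most two sign changes at time $t_*$.

At time $t_*$ we have $\rho^l_i<\delta$. So $u^l-U_z$ cannot be positive on both sides of the neck, since that would give four sign changes. It is positive somewhere to the right of the neck when $z=\xi+c$, and somewhere to the left when $z=\xi-c$. Both conditions are open in $z$. Hence for some $z$ neither holds, and $u^l\le U_z$ on $J_z$.

This inequality persists until time $t_*+\tau$, so $\rho_i^l\le\delta$ on $[t_*,t_*+\tau]$. Letting $l\to\infty$ and then $\delta\to0$ proves Claim 2.

The two claims contradict each other. ∎

## 3. Backwards asymptotics

### 3.1 Confinement to a slab

**Proposition 3.1.** *An ancient rotational flow of finite entropy is a shrinking sphere, an ancient oval or a stack. A stack of $k$ pancakes has entropy $2k$.*

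*Proof.* Translate so that the origin lies inside $M_0$, and put $\hat M_t=|t|^{-1/2}M_t$. By Huisken's monotonicity formula [Hu2], the Gaussian area of $\hat M_t$ tends to the entropy $\Theta$ as $t\to-\infty$, and
$$\int_{-\infty}^{-1}\frac{dt}{|t|}\int_{\hat M_t}\big|\vec H+\tfrac12X^\perp\big|^2e^{-|X|^2/4}<\infty .$$
Call a sequence $t_l\to-\infty$ *good* if the inner integral tends to zero along it. For any sequence $t_l\to-\infty$ there is a good sequence $t_l'\ge t_l$ with $t_l'/t_l\to1$.

**Claim 1: Either the flow is a sphere or an oval, or every blow-down is the hyperplane $\{x=0\}$ with multiplicity $\Theta$.**

Along a good sequence, the profile curves of $\hat M_t$ have locally bounded length in $\{r>0\}$. They solve the shrinker equation up to an error tending to zero in $L^2_{\rm loc}$. So they subconverge in $C^1_{\rm loc}$, with finite multiplicities, to a locally finite union of solutions. These are disjoint, since the curves are embedded, and $x$ is monotone along each. By the entropy bound, no Gaussian area is lost on the axis or at infinity.

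With $'$ denoting the arclength derivative and $\omega=r^{n-1}e^{-|X|^2/4}$, the shrinker equation is $(\omega X')'=\nabla\omega$. Consider an end of a solution that stays bounded, so that $r\to0$ along it. There $\omega r'$ is increasing, so $r$ is eventually monotone and the end has finite length. Integrating $(\omega x')'=-x\omega/2$ from the axis then gives $|dx/dr|\le Cr$. Thus the end closes up smoothly.

Each limit curve therefore generates a complete embedded shrinker of revolution. By Kleene and Møller [KM, Theorem 2], such a shrinker is the hyperplane, the round cylinder, the round sphere, or is generated by a closed curve. The last case is excluded because $x$ is monotone. The profiles of the first three cross pairwise, so only one of them occurs.

The sphere and the cylinder occur with multiplicity one, because the profiles are graphs. They have distinct Gaussian areas in $(1,2)$, so the case that occurs is determined by $\Theta$. Blow-downs are self-similar [Wh1], so the limit along good sequences identifies them all.

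If the blow-down is the sphere, then $M_t$ is convex for $t\ll0$ by local regularity [Wh2]. It shrinks to a round point [Hu1], so equality holds in the monotonicity formula and the flow is a shrinking sphere. If the blow-down is the cylinder, the flow is a cylinder, a bowl or an ancient oval, by [CHH] for $n=2$ and by [CHHW] for $n\ge3$. Being closed, it is an oval. This proves Claim 1.

From now on assume the blow-down is the hyperplane. Put $W(t)=\max(-a(t),b(t))$, which is nonincreasing.

**Claim 2: $W(t)=o(\sqrt{|t|})$.**

By upper semicontinuity of Gaussian density, all limit points of $\hat M_t$ lie in $\{x=0\}$. Suppose $b(t_l)\ge\epsilon\sqrt{|t_l|}$ with $t_l\to-\infty$. Then the regions enclosed by $\hat M_{t_l}$ contain the point $(\epsilon/2,0)$, and hence contain arbitrarily large balls. Comparison with spheres shows that the flow never becomes extinct, which is absurd. The same argument applies to $a$.

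**Claim 3: For some $k$ the flow has type $k$ for $t\ll0$. Moreover $\Theta=2k$, and $\rho_i(t)/\sqrt{|t|}\to\infty$ at every tip.**

Suppose that at some time there are $2k-1$ critical points, all nondegenerate. By (S) they can be followed backwards along disjoint curves of local maxima and minima, as in [CSSZ1]. By (2.2), for $t\ll0$ the maxima have $r\ge\sqrt{|t|}$ and the minima have $r\le C\sqrt{|t|}$.

Along a good sequence, for any $\epsilon>0$, the rescaled profile eventually consists of $\Theta$ nearly vertical arcs in $\{\epsilon\le r\le1/\epsilon\}$. So the maxima lie above this range and the minima lie below it. This gives $2k\le\Theta$.

The number of critical points is therefore constant for $t\ll0$, and then $\Theta=2k$. The last assertion holds along good sequences. It holds in general because tip radii decrease in time.

**Claim 4: $W(t)$ is bounded.**

Fix $t\ll0$ and a tip $i$, and write $W=W(t)$. For $t\le s\le t/2$ and $|x|\le W$, the function
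$$\rho_i(t)+W-\frac{x^2}{W}-\frac{2(s-t)}{5W}$$
is a supersolution of the equation for $u$. It stays above $u$ on $[x_{i-1},x_{i+1}]$ as long as its minimum exceeds $C\sqrt{|t|}$, the bound for the necks. If its minimum reached that value at some $s\le t/2$, we would have $\rho_i(s)\le C\sqrt{|t|}+W$, contrary to Claims 2 and 3. Hence
$$\rho_i(t)\ge R:=\frac{|t|}{5W(t)},\qquad\text{and}\qquad \frac{R}{\sqrt{|t|}}\to\infty .$$

The first and last sheets are thus graphs over $B_R\times[t-R^2,t]$. By (I),
$$|W'(t)|\le CR^{-2}W(-2R^2).$$
By Claim 2 the right side is $o(1/R)=o(W(t)/|t|)$. Therefore $W(t)\le|t|^{1/10}$ for $t\ll0$. Substituting this bound gives $|W'|\le CR^{-9/5}\le C|t|^{-3/2}$, which is integrable. This proves Claim 4, so the flow is a stack.

Finally, any stack satisfies $|M_t\cap\{r\le R\}|\le C(R^n+R^{n-1})$ for all $R$ and all $t\ll0$, since its sheets are monotone. So the Gaussian areas of $\hat M_t$ are bounded, its entropy is finite, and Claim 3 applies. ∎

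### 3.2 The sheets

The next estimates will also be used for the approximating flows in Section 5. We therefore consider a flow of type $k$ on $[-T,0]$, where $T\le\infty$. We assume that it lies in $\{|x|\le W\}$ with $W\ge1$, and that it has radii $V\in\mathcal A_k$ at time $0$. In this subsection constants depend only on $n$, $W$ and $V$.

**Lemma 3.2.** *There are $\beta>0$, $L\ge1$ and $t_0<0$ such that, for $-T\le s\le t\le t_0$, every neck has radius $\rho_i(t)<L/2$ and every tip satisfies*
$$\rho_i(s)\ge\rho_i(t)+\beta(t-s)-1,\qquad\rho_i(t)\ge\beta|t|/2.\tag{3.1}$$

*Proof.* Let $i$ be odd. Choose $c_0$ strictly between $\max\rho_{i\pm1}(0)$ and $\rho_i(0)$, and let $c(t)=(c_0^2-2(n-1)t)^{1/2}$. By (2.2), for $t\le0$,
$$\rho_{i\pm1}<c,\qquad \rho_i^2-c^2\ge\rho_i(0)^2-c_0^2 .$$
Put $\beta_0=1/(4W^2)$, and fix $t_1\le0$ with $c(t_1)\ge(n-1)/\beta_0$. For $t\le t_1$, wherever $\zeta=u-c$ is positive it satisfies
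$$\zeta_t\le(\arctan\zeta_x)_x+\beta_0\min(\zeta,1).$$
If $\gamma>0$ solves $\gamma'=-\beta_0\min(\gamma,1)$, then $\gamma-\min(\gamma,1)\,x^2/(2W^2)$ is a positive supersolution on $|x|\le W$.

Take $\gamma(s)=\rho_i(s)-c(s)+\frac12$. Comparison on $[x_{i-1},x_{i+1}]$ gives $\rho_i-c\le\gamma$ on $[s,t_1]$. In particular $\gamma(t_1)$ is bounded below by a positive constant, so $\gamma'\le-\beta$ on $[s,t_1]$ for some $\beta>0$. Since $c$ is decreasing, (3.1) follows.

Now let $i$ be even, put $L_0=(n-1)/\beta_0$, and suppose $\rho_i(s)\ge L_0+1$ with $s\ll0$. The function $L_0+x^2/(2W^2)+\beta_0(t-s)$ is a subsolution of the equation for $u$. By (3.1), it stays below the adjacent tips until time $s+|s|^{2/3}$. At that time $\rho_i\ge\beta_0|s|^{2/3}$, which contradicts (2.2). ∎

Put $\sigma_j=(-1)^{j+1}$, so that $\sigma_jv_j$ increases with $r$. Let $R_j(t)$ be the radius of the tip at which sheet $j$ ends, and put $\mu=\beta/n$. We consider the following inequalities for $t\le t_0$:
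$$\sigma_j(v_j-h_j)\le\eta+Ce^{-\mu(R_j(t)-r)}\quad\text{on the whole sheet},\tag{3.2}$$
$$\sigma_j(v_j-h_j)\ge-\eta-Cr^{2-n}\quad\text{for }r\ge L.\tag{3.3}$$

**Lemma 3.3.**

*(a) If $T=\infty$, there are numbers $h_j$ such that $v_j(r,t)\to h_j$ as $t\to-\infty$. The convergence is uniform for $r/\sqrt{|t|}$ in compact subsets of $(0,\infty)$, and of $[0,\infty)$ when $j\in\{1,2k\}$. Moreover (3.2) and (3.3) hold with $\eta=0$.*

*(b) If $T<\infty$, and at time $-T$ we have $|v_j-h_j|\le\eta$ for all $j$ and all $r$ strictly between $\rho_{j-1}$ and $\rho_j$, then (3.2) and (3.3) hold.*

*Proof.* By reflection we may take $j$ odd.

(a) By (I) and Lemma 3.2, the functions $v_j(\Lambda r,\Lambda^2t)$ subconverge as $\Lambda\to\infty$ to a bounded ancient solution of the heat equation on $\mathbb R^n\setminus\{0\}$. The singularity is removable, so the limit is a constant $h_j$. For $j=1$ the convergence also holds across the axis. Hence there are $s_l\to-\infty$, $\Lambda_l\to\infty$ and $\epsilon_l\to0$ with
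$$|v_j(r,s_l)-h_j|\le\epsilon_l\qquad\text{for }\Lambda_l^{-1}\le r/\sqrt{|s_l|}\le\Lambda_l .$$

Fix $t\le t_0$. On $M_s\cap\{x\le x_j(s)\}$, for $s_l\le s\le t$, compare $x$ with
$$h_j+\epsilon_l+2W\,\frac{r^2+2n(s-s_l)}{\Lambda_l^2|s_l|}+Ce^{n\mu^2(s-t)}\frac{\cosh\mu r}{\cosh\mu\rho_j(t)} .$$
This is a supersolution by (2.5). It is at least $x$ at time $s_l$. For $C$ large, it is at least $x$ on the boundary $r=\rho_j(s)$, by (3.1). So it is at least $x$ throughout, and letting $l\to\infty$ gives (3.2).

This argument applies to every subsequential limit $h_j$. Applying (3.2) for one such limit along the subsequence defining another shows that they are equal.

Inequality (3.3) is trivial for $n=2$. For $n\ge3$, compare $x$ on $M_s\cap\{x\ge x_{j-1}(s),\ r\ge L\}$ with the subsolution
$$h_j-\epsilon_l-2W\Big(\frac Lr\Big)^{n-2}-2W\Big(\frac{|s_l|}{\Lambda_l^2\,(r^2+s-s_l)}\Big)^{1/4},$$
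and let $l\to\infty$.

(b) Use the same barriers starting at time $-T$, with $\eta$ in place of $\epsilon_l$ and without the terms containing $\Lambda_l$. ∎

For a stack, Lemma 3.3(a), the monotonicity of the sheets and (I) give
$$\partial_rv_j(r,t)\to0\qquad\text{if }\ t\to-\infty,\ \ r\ge\sqrt{|t|}\ \text{ and }\ R_j(t)-r\to\infty.\tag{3.4}$$
With $\lambda=\mu\beta/2$, inequalities (3.1) and (3.2) give, at each neck $i$ and for $r\le L$,
$$h_i-Ce^{\lambda t}\le v_i\le v_{i+1}\le h_{i+1}+Ce^{\lambda t}.\tag{3.5}$$
Also, by (I), the angles $\theta_j$ in (2.3) at level $L$ are bounded below by a positive constant.

### 3.3 The necks

**Lemma 3.4.** *Let $i$ be a neck of a stack. If $d_i=0$, then $\rho_i(t)\le Ce^{\lambda t/2}$ for $t\ll0$. If $n=2$, then $d_i=0$.*

*Proof.* Suppose $d_i=0$. By (3.5) and (2.3),
$$0\le A_i(L,t)\le Ce^{\lambda t},\qquad \partial_tA_i\le-c+Ce^{\lambda t}/\rho_i .$$
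Put $\delta=\rho_i(s)$. By (2.2), $\rho_i\ge\delta/2$ on $[s,s+\delta^2/(4n)]$. If $s\ll0$ and $\delta\ge C_1e^{\lambda s/2}$ with $C_1$ large, then $A_i$ becomes negative on this interval. This proves the first assertion.

Now suppose $n=2$ and $d=d_i>0$. Fix a small $\delta$ with $K\delta\le d/4$. By Lemma 2.1, for $t\ll0$ the part of the profile between the adjacent tips with $r\le\delta$ has width at most $d/4$. So $x$ varies by at least $d/2$ along the part $\gamma$ of sheets $i$ and $i+1$ with $\delta\le r\le\sqrt{|t|}$.

Since the sheets are monotone, $\int_\gamma r^{-1}\le C\log|t|$. The Cauchy–Schwarz inequality gives
$$\int_{M_t\cap\{r\le\sqrt{|t|}\}}|\nabla x|^2\ \ge\ 2\pi\int_\gamma r|\nabla x|^2\ \ge\ \frac c{\log|t|}.$$
Let $\Phi$ be the backwards heat kernel centred at the spacetime origin. Huisken's formula yields
$$\frac d{dt}\int_{M_t}x^2\Phi\le-2\int_{M_t}|\nabla x|^2\Phi\le-\frac{c}{|t|\log|t|}.$$
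The right side is not integrable at $-\infty$, whereas $0\le\int x^2\Phi\le2kW^2$. This is a contradiction. ∎

For $n\ge3$ a catenoid lies in a slab whose width is proportional to its waist radius. So if $d_i>0$, exactly one catenoid $r=U(x)$ is asymptotic to $\{x=h_i\}$ and $\{x=h_{i+1}\}$. We state the next result for a sequence of flows. For a stack, take the constant sequence.

**Proposition 3.5.** *Let $n\ge3$, let $i$ be even, and let $d_i>0$. Let $u^l$ be flows on $[-T_l,0]$ as in Section 3.2, with the same $W$ and $V$ and with $T_l\to\infty$. Suppose they satisfy (3.2) and (3.3) with $\eta=\eta_l\to0$. Then, after passing to a subsequence, for every compact $J\subset(h_i,h_{i+1})$,*
$$\lim_{t\to-\infty}\ \limsup_{l\to\infty}\ \sup_J|u^l(\cdot,t)-U|=0 .$$

*Proof.* The following estimates hold on any compact interval of sufficiently negative times once $l$ is large, with constants independent of the interval. By (3.1)–(3.3) and (I),
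$$|\partial_rv_j|\le Cr^{1-n}\qquad\text{for }2L\le r\le4\sqrt{|t|}.$$

Let $N_t$ be the part of the hypersurface between tips $i-1$ and $i+1$. Let $\phi_R=\phi(r/R)$, where $\phi$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$E_R(t)=\int_{N_t}\phi_R^2-2\int_{\mathbb R^n}\phi_R^2 .$$
For $2L\le R\le\sqrt{|t|}$ we have $|E_R|\le C$ and $|E_{2R}-E_R|\le CR^{2-n}$. Moreover
$$E_R'\le-\tfrac12\int_{N_t}\phi_R^2H^2+2\int_{N_t}|\nabla^\perp\phi_R|^2\le-\tfrac12\int_{N_t}\phi_R^2H^2+CR^{-n}.$$

Use $R=2^q$ on $[-4^{q+1},-4^q]$ and sum over $q$. Since $n\ge3$, the errors are summable. For a fixed $t_1\ll0$ and all $t<t_1$ we obtain
$$\limsup_{l\to\infty}\int_t^{t_1}D_l\le C,\qquad\text{where }D_l(t)=\int_{N_t\cap\{r\le\sqrt{|t|}/2\}}H^2 .$$
Pass to a subsequence along which $D_l\,dt$ converges weakly to a finite measure. Then $\limsup_l\int_{t-1}^tD_l\to0$ as $t\to-\infty$.

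Suppose the conclusion fails. Then there are $t_q\to-\infty$ and $l_q\to\infty$ such that $\sup_J|u^{l_q}(\cdot,t_q)-U|\ge\epsilon$ and $\int_{t_q-1}^{t_q}D_{l_q}\to0$. Choose $t_q'\le t_q$ with $t_q-t_q'\to0$ and $D_{l_q}(t_q')\to0$.

The profiles of $N_{t_q'}$ subconverge in $C^1_{\rm loc}(\{r>0\})$ to profiles of minimal hypersurfaces. By (3.2) and (3.3), the two limiting sheets are asymptotic to $x=h_i$ and $x=h_{i+1}$.

If the neck radius tends to zero, both limiting sheets reach the axis and are therefore hyperplanes. They are a distance $d_i$ apart, which contradicts Lemma 2.1. So the neck radius has a positive limit, and the limit profile is $U$.

Since $t_q-t_q'\to0$, comparison with small spheres above and below the graph gives $u^{l_q}(\cdot,t_q)\to U$ on $J$. This is a contradiction. ∎

### 3.4 The tips

**Proposition 3.6.** *Let $i$ be a tip of a stack with $d=d_i>0$. Put $J=(h_i,h_{i+1})$ and $G(x)=\frac d\pi\log\sin\frac{\pi(x-h_i)}d$. As $t\to-\infty$,*
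$$u(x,t+s)-\rho_i(t)\to G(x)-\pi s/d$$
*smoothly on compact subsets of $J\times\mathbb R$. In particular, $x_i(t)$ tends to the midpoint $\bar x$ of $J$, and $\rho_i(t)/|t|\to\pi/d$.*

*Proof.* Put $\omega(x)=1+|\log\operatorname{dist}(x,\partial J)|$. Applying (3.2) to sheets $i$ and $i+1$ gives, locally uniformly in $x\in J$ for $t\ll0$,
$$\rho_i(t)-C\omega(x)\le u(x,t)\le\rho_i(t).$$
So the enclosed region contains a ball of radius $d/4$ within bounded distance of the tip. Comparison with spheres gives $|\rho_i(t+s)-\rho_i(t)|\le C(1+|s|)$.

By (I), along a subsequence of any $t_l\to-\infty$, the functions in the statement converge smoothly to a solution $Y$ of $Y_s=(\arctan Y_x)_x$ on $J\times\mathbb R$. It satisfies $|Y(x,s)-Y(\bar x,s)|\le C\omega(x)$.

For $\ell=\rho_i(t_l)-\Lambda$, equation (2.1) gives
$$\frac d{dt}\int_{v_i(\ell,t)}^x(u-\ell)=\arctan u_x(x,t)-\theta_i+O(1/\ell).$$
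Let $l\to\infty$ and then $\Lambda\to\infty$. By Lemma 3.3, $v_i(\ell,t)\to h_i$, and by (3.4), $\theta_i\to\pi/2$. Arguing in the same way on the other side, we obtain
$$\partial_s\int_{h_i}^xY=\arctan Y_x-\frac\pi2,\qquad\partial_s\int_x^{h_{i+1}}Y=-\arctan Y_x-\frac\pi2 .$$

Thus $\int_JY$ decreases at rate $\pi$. So for some constant $c$, the function $Y-(G-\pi s/d+c)$ has mean zero on $J$ for all $s$. It is then bounded by $C\omega$. Let $\Psi$ be its primitive vanishing at $h_i$. Then $\Psi$ tends to zero at both ends of $J$, uniformly in $s$, and
$$\Psi_s=\arctan(G'+\Psi_{xx})-\arctan G' .$$

If $\Psi\not\equiv0$, some smooth limit of time translates of $\Psi$ attains a nonzero extremum at an interior point. This contradicts the strong maximum principle. Hence $Y=G-\pi s/d+c$.

Finally, $x_i$ is the only local maximum of $u$ between the adjacent necks. So $x_i\to\bar x$ and $c=0$. ∎

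**Lemma 3.7.** *The heights of a stack are admissible. If $i$ is a tip with $d_i=0$, then $\rho_i(t)\ge e^{c|t|}$ for $t\ll0$.*

*Proof.* Let $i$ be odd with $d_i=0$. By (2.3), for $t\ll0$,
$$\int_L^{\rho_i}(v_{i+1}-v_i)\,dr=A_i(L,t)\ge c|t|.\tag{3.6}$$
By (3.3) the integrand is at most $Cr^{2-n}$. This contradicts (3.6) when $n\ge4$. When $n=3$ it gives $\rho_i\ge e^{c|t|}$.

Now suppose, in any dimension, that also $d_{i-1}=d_{i+1}=0$. Let $P_t$ be the part of sheets $i$ and $i+1$ with $r\ge L$. By (3.5) and the monotonicity of the sheets, $|x-h_i|\le Ce^{\lambda t}$ on $P_t$. If $i=1$ or $i=2k-1$, we also use that $h_1\le a(t)$ and $b(t)\le h_{2k}$, which hold because $a$ and $b$ are monotone.

Compare $\pm(x-h_i)$ on $P_t$, for $t\ge s$, with $Ce^{\lambda t-\sqrt\lambda(r-L)}+Ce^{\lambda s}$, and let $s\to-\infty$. This gives $v_{i+1}-v_i\le Ce^{-\sqrt\lambda r}$, which contradicts (3.6). Together with Lemma 3.4, this proves admissibility in all dimensions. ∎

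## 4. Uniqueness

Let $u$ and $\tilde u$ be stacks of $k$ pancakes, intact at time $0$, with the same heights and the same radii at time $0$. Fix $\epsilon>0$ and put $\hat u(x,t)=\tilde u(x-\epsilon,t)$. Its sheets are $\hat v_j=\tilde v_j+\epsilon$.

By (2.2), at each time $t\le0$ every tip of either flow is higher than the adjacent necks of both flows. So $v_j$ and $\hat v_j$ are defined on a common nondegenerate interval of $r$. On this interval put
$$w_j=(-1)^j(v_j-\hat v_j).$$

Read the functions $w_1,\dots,w_{2k}$ one after another, in the direction in which the profile is traversed. Thus $r$ increases for odd $j$ and decreases for even $j$. Let $N(t)$ be the total number of sign changes, including those at the $2k-1$ **junctions** where one function ends and the next begins.

The zeros of $w_j$ are the intersection points of the two $j$-th sheets. Near such a point, $w_j$ has the sign of $u-\hat u$. The flows $u$ and $\hat u$ have different heights, so $N(t)$ is finite by (S).

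**Lemma 4.1.** *$N$ is nonincreasing on $(-\infty,0]$.*

*Proof.* Since $N$ is lower semicontinuous, it suffices to show that $N(t)\le N(t_1)$ for $t$ slightly larger than a given $t_1<0$.

On each side of each junction, mark a value of $r$ close to the junction. Choose it so that, at time $t_1$, the relevant $w_j$ does not vanish at the mark or strictly between the mark and the junction. Between two marks on the same sheet, and between the axis and a mark, the number of sign changes does not increase, by (S). It remains to consider the stretch between the two marks around a junction $i$. There are three cases at time $t_1$.

*Case 1: neither $w_i$ nor $w_{i+1}$ vanishes at the junction.* Then the signs on the stretch persist for nearby times.

*Case 2: the $i$-th critical points of $u$ and $\hat u$ are the same point of the plane.* For $t$ near $t_1$, the sign of $w_i(r)$ is the sign of $u-\hat u$ at $x=\min(v_i,\hat v_i)(r)$. Likewise, the sign of $w_{i+1}(r)$ is the sign of $u-\hat u$ at $x=\max(v_{i+1},\hat v_{i+1})(r)$.

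These values of $x$ increase along the stretch. So the stretch has no more sign changes than $u-\hat u$ has on a small fixed interval around the common point, with equality at time $t_1$. Now apply (S) to $u-\hat u$ on that interval.

*Case 3: the $i$-th critical point of one profile lies in the interior of sheet $i$ or $i+1$ of the other.* Suppose for instance that it is a tip of $u$ lying on sheet $i$ of $\hat u$; the other possibilities are symmetric.

For $t$ near $t_1$, we have $w_{i+1}<0$ on its part of the stretch. Since $\partial_rv_i\to\infty$ at the tip, $w_i$ is strictly decreasing on its part, and it is positive at the mark. So the stretch has exactly one sign change for all $t$ near $t_1$. ∎

**Lemma 4.2.** *$N(t)=2k-1$ for $t\ll0$.*

*Proof.* Cut each $w_j$ at $r=\sqrt{|t|}$. For $t\ll0$, $w_j$ is positive there for odd $j$ and negative for even $j$. The cuts produce two end pieces and one piece around each junction.

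On the end pieces, $v_j-\tilde v_j\to0$ uniformly by Lemma 3.3, so there are no sign changes.

The same uniform convergence holds on the piece around a junction with $d_i=0$, by the monotonicity of the sheets. It also holds around a neck with $d_i>0$, by Proposition 3.5, (3.2) and (3.3). Each of these pieces therefore has exactly one sign change, at the junction.

Now let $i$ be a tip with $d_i>0$. We claim that for $t\ll0$,
$$u_x<\hat u_x\quad\text{at every zero of $w_i$ or $w_{i+1}$ in this piece.}$$
Consider a sequence of zeros $x=v_i(r,t)=\tilde v_i(r,t)+\epsilon$ with $t\to-\infty$. Then $h_i+\epsilon-o(1)\le x\le\bar x+o(1)$, so $u_x=G'(x)+o(1)$ by Proposition 3.6. After passing to a subsequence there are two possibilities.

- If $x-\epsilon$ stays away from $h_i$, then $\hat u_x=G'(x-\epsilon)+o(1)$, and $G'$ is strictly decreasing.
- If $x-\epsilon\to h_i$, then $\tilde\rho_i-r\to\infty$ by Proposition 3.6, and $\hat u_x\to+\infty$ by (3.4).

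This proves the claim on sheet $i$. Sheet $i+1$ is treated in the same way, with the roles of the two flows exchanged.

So each of $w_i$ and $w_{i+1}$ changes sign at most once in this piece, and only from $+$ to $-$. The piece begins positive and ends negative. It can have more than one sign change only if $w_i<0<w_{i+1}$ at the junction. That would mean
$$v_i-\tilde v_i>\epsilon\quad\text{and}\quad v_{i+1}-\tilde v_{i+1}>\epsilon\qquad\text{at }r=\min(\rho_i,\tilde\rho_i).$$
If $\rho_i\le\tilde\rho_i$, the second difference is at most $x_i-\tilde x_i$. If $\rho_i\ge\tilde\rho_i$, the first one is. Since $x_i-\tilde x_i\to0$, this is impossible for $t\ll0$. ∎

**Proposition 4.3.** *$u=\tilde u$.*

*Proof.* At time $0$ the radii agree, so corresponding sheets have the same domain. The differences $v_j-\tilde v_j$ then join up to a continuous function $f$ on an interval, with value $x_i-\tilde x_i$ at junction $i$. On the $j$-th part of this interval, $w_j=(-1)^j(f-\epsilon)$.

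Suppose $f$ is not constant. Choose $\epsilon\ne0$ strictly between $\min f$ and $\max f$ and different from every $x_i-\tilde x_i$. By exchanging $u$ and $\tilde u$ we may assume $\epsilon>0$.

Each of the $2k-1$ junctions is then a sign change, because of the factor $(-1)^j$. In addition, $f-\epsilon$ changes sign within some sheet. So $N(0)\ge2k$, contradicting Lemmas 4.1 and 4.2.

Thus $f$ is constant, and $u(\cdot,0)$ is a translate of $\tilde u(\cdot,0)$. By the last part of (S), the two flows differ by this translation for all $t\le0$. They have the same heights, so the translation is trivial. ∎

## 5. Construction of the ancient solutions

Fix an admissible $h$ and $V\in\mathcal A_k$, and put $W=\max|h_j|+7k$.

### 5.1 Old-but-not-ancient approximating flows

Our initial data are smoothed step functions. Given $T\ge1$, put $\delta=1/T$ and $z_j=h_j+3j\delta$.

Fix smooth increasing bijections $\chi_j:[-1,1]\to[0,1]$ with positive derivative in the interior. We take all their derivatives to vanish at the endpoints, except that $\chi_1'(-1)>0$ and $\chi_{2k}'(1)>0$. For $\rho\in\mathcal A_k$, with $\rho_0=\rho_{2k}=0$, define $u^\rho$ by
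$$(u^\rho)^2=\begin{cases}\rho_i^2&\text{on }[z_i+\delta,\ z_{i+1}-\delta],\\[2pt] \rho_{j-1}^2+(\rho_j^2-\rho_{j-1}^2)\,\chi_j\big((x-z_j)/\delta\big)&\text{on }[z_j-\delta,\ z_j+\delta].\end{cases}$$
This generates a smooth closed hypersurface in $\{|x|\le W\}$ that depends smoothly on $\rho$. Each plateau has length at least $\delta$. The hypothesis of Lemma 3.3(b) holds with $\eta=7k/T$.

**Proposition 5.1.** *For every $T\ge1$ there is $\rho\in\mathcal A_k$ such that the flow starting from $u^\rho$ at time $-T$ is smooth and of type $k$ on $[-T,0]$, and has radii $V$ at time $0$.*

*Proof.* Let $\mathcal D\subset\mathcal A_k\times[-T,0]$ be the set of $(\rho,t)$ for which this flow is smooth and of type $k$ on $[-T,t]$. Let $F(\rho,t)\in\mathcal A_k$ be its vector of radii at time $t$.

By (S), $u_x$ never has more than $2k-1$ sign changes. By continuous dependence on initial data, $\mathcal D$ is therefore relatively open and $F$ is continuous. Also $F(\cdot,-T)$ is the identity of $\mathcal A_k$.

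We claim that $F^{-1}(V)$ is compact. Let $F(\rho^l,t_l)=V$. By (2.2), the following hold on $[-T,t_l]$, uniformly in $l$:

- the neck radii are less than some $\ell$;
- the tip radii are bounded below;
- the differences of the squares of adjacent radii are bounded away from zero.

At a tip, (2.4) bounds $A_i(\ell,-T)$ from above, while $A_i(\ell,-T)\ge\delta(\rho^l_i-\ell)$. So the initial tip radii are bounded above. Lemma 2.1, applied to the plateaus, bounds the initial neck radii from below.

Hence a subsequence of $(\rho^l,t_l)$ converges to some $(\rho,t)\in\mathcal A_k\times[-T,0]$. Short time existence and Lemma 2.2 give uniform curvature bounds on $[-T,t_l]$. So the flow from $u^\rho$ is smooth up to time $t$. It has type $k$, because adjacent radii stay separated. Thus $(\rho,t)\in\mathcal D$, which proves the claim.

The Brouwer degree of $F(\cdot,t)$ at $V$ is therefore independent of $t$. It equals $1$ at $t=-T$, so $F(\cdot,0)$ attains the value $V$. ∎

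### 5.2 Regularity and heights of the limit

Let $u^l$ be flows given by Proposition 5.1 with $T_l\to\infty$. They satisfy Lemma 3.2, and they satisfy (3.2) and (3.3) with $\eta_l\to0$. All constants are independent of $l$. The next lemma prevents a tip from escaping to infinity in finite backward time.

**Lemma 5.2.** *For each $t\le0$, the tip radii $\rho_i^l(t)$ are bounded as $l\to\infty$.*

*Proof.* Suppose $\rho_i^l(t_1)\to\infty$ along a subsequence. Tip radii decrease in time, so we may assume $t_1\le t_0$, and the same holds at all earlier times.

By (I), sheets $i$ and $i+1$ subconverge smoothly on $\{r\ge L,\ t\le t_1\}$ to functions $v_i$ and $v_{i+1}$. By (3.2), $v_i\le h_i$ and $v_{i+1}\ge h_{i+1}$. Apply (2.4) on $[t,0]$, at a level above all the necks on that interval. By Fatou's lemma,
$$\int_L^\infty(v_{i+1}-v_i)(r,t)\,dr<\infty\qquad\text{for every }t\le t_1.\tag{5.1}$$
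This is a contradiction if $d_i>0$.

If $d_i=0$, admissibility gives $n=3$ and, after a reflection, $d_{i-1}>0$. Put $p=h_i-v_i$. Then $0\le p\le v_{i+1}-v_i$, and $p\le C/r$ by (3.3). By (I), $\mathcal L_\alpha p=0$ with $1-Cr^{-4}\le\alpha\le1$. So $\psi=r^{-1}+r^{-2}$ satisfies $\mathcal L_\alpha\psi\le0$ on $\{r\ge L'\}$ if $L'$ is large.

Proposition 3.5, applied to neck $i-1$, gives $c>0$ and $t_2\le t_1$ such that $p(L',t)\ge c\psi(L')$ for $t\le t_2$. By (2.5) and the maximum principle,
$$c\psi-p\le C(r^2+t-s)^{-1/4}\qquad\text{for }r\ge L',\ s\le t\le t_2 .$$
Letting $s\to-\infty$ gives $p\ge c/r$. This contradicts (5.1). ∎

**Proposition 5.3.** *There is a stack of $k$ pancakes with heights $h$ that is intact at time $0$ with radii $V$.*

*Proof.* By Lemma 5.2 and (2.2), Lemma 2.2 applies to the flows $u^l$ on every interval $[s_0,0]$. A subsequence therefore converges smoothly to an ancient flow in $\{|x|\le W\}$. The limit is rotational by (G). It has type $k$ on $(-\infty,0]$, because adjacent radii stay separated by (2.2). Its radii at time $0$ are $V$.

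The limit satisfies (3.2) and (3.3) with $\eta=0$. Let $h'$ denote its heights. For $n\ge3$ these two inequalities give $h'=h$.

For $n=2$, (3.2) gives $\sigma_j(h_j'-h_j)\le0$. At each neck $i$, admissibility then gives
$$h_i'\ge h_i=h_{i+1}\ge h_{i+1}'\ge h_i',$$
so equality holds throughout. The limit also lies in $\{h_1\le x\le h_{2k}\}$, since each $u^l$ lies within $\eta_l$ of that slab. Hence $h_1'=h_1$ and $h_{2k}'=h_{2k}$. ∎

*Proof of Theorem 1.1.* Item 1 is Proposition 3.1. Item 2 follows from Lemmas 3.3 and 3.7. Item 3 follows from Propositions 4.3 and 5.3. ∎

*Proof of Theorem 1.2.* Item 1 follows from Lemma 3.3 and (I). For a positive gap, item 2 follows from Proposition 3.5 and (I). For a zero gap it follows from (3.2) and Lemma 3.4. Item 3 is Proposition 3.6 together with Lemma 3.7. ∎

*Proof of Corollary 1.3.* Rescalings and spacetime translates of the pancake of [BLT] realize every admissible $h$ and every radius for $k=1$. By uniqueness they are the only stacks with $k=1$. Stacks with $k\ge2$ have entropy at least $4$, and those with $k=2$ have entropy exactly $4$. This proves item 1.

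When $n=2$ and $k\ge2$, every gap vanishes. The curvature at a neck is at least $1/\rho_i$, which tends to infinity by Lemma 3.4. This proves item 2. ∎
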